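\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\I}{\mathbb I}
\newcommand{\E}{\mathbb E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Variational and jump estimates for discrete balls]{Optimal dimension-dependent variational and jump estimates for averages over discrete Euclidean balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_n$ be the average over the ball $\{x\in\Z^d:|x|^2\le n\}$. We determine how the variational and jump inequalities for $(M_n)_{n\ge1}$ depend on the dimension. For $1<p<\infty$ and $2<r<\infty$, the best constant in the $r$-variational inequality on $\ell^p(\Z^d)$ is of order $d^{1/r}$, and the best constant in the jump inequality is of order $d^{1/2}$. When $p\ge r$, the first constant equals
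$$\kappa_r\,d^{1/r}+O(1)$$
with an explicit $\kappa_r$. This growth is caused by parity alone. The averages over the even points of the balls, and those over the odd points, satisfy dimension-free jump and variational inequalities over all radii, for every $1<p<\infty$. So does $M_n$ when the parity of $n$ is fixed. This strengthens the dimension-free maximal theorem by which Hormozi, Niksi\'nski and Wr\'obel recently answered a question of Stein.
\end{abstract}
\maketitle

\section{Introduction}

The Hardy--Littlewood averages of a function $F$ on $\R^d$ are
$$\cM_RF(x)=\frac1{\vol(R)}\int_{|y|\le R}F(x-y)\,dy,\qquad R>0,$$
where $\vol(R)$ is the volume of a Euclidean ball of radius $R$. Stein \cite{S2} (see also \cite{SS}) discovered that their maximal function is bounded on $L^p(\R^d)$, $p>1$, with a constant independent of $d$.

The fluctuations of a family of numbers $(a_n)_{n\in\I}$, $\I\subset\R$, are measured by its $r$-variation
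$$V^r(a_n:n\in\I)=\sup_{n_0<\dots<n_J}\Big(\sum_{j=1}^J|a_{n_j}-a_{n_{j-1}}|^r\Big)^{1/r}$$
and by its number of $\lambda$-jumps $\cN_\lambda(a_n:n\in\I)$. The latter is the supremum of all $J$ for which there are $m_1<n_1\le m_2<\dots\le m_J<n_J$ in $\I$ with $|a_{n_j}-a_{m_j}|>\lambda$ for every $j$. For a family of operators we write
\begin{align*}
\cV_{p,r}(T_n:n\in\I)&=\sup_{\|f\|_p\le1}\|V^r(T_nf:n\in\I)\|_p,\\
\cJ_p(T_n:n\in\I)&=\sup_{\|f\|_p\le1}\ \sup_{\lambda>0}\|\lambda\,\cN_\lambda(T_nf:n\in\I)^{1/2}\|_p .
\end{align*}
Bounds for $\cJ_p$, $1<p<\infty$, imply bounds for $\cV_{p,r}$, $r>2$, and these imply maximal inequalities.

Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW1} showed that $\cV_{p,r}(\cM_R:R>0)$ is bounded independently of $d$ for $1<p<\infty$ and $r>2$. Mirek, Stein and Zorin-Kranich \cite{MSZ2} reached the endpoint:
\begin{equation}\label{cont}
\cJ_p(\cM_R:R>0)\le C_p,\qquad 1<p<\infty,\quad d\ge1 .
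\end{equation}

Our subject is the discrete counterpart of \eqref{cont}. For $n\in\N=\{1,2,\dots\}$ let
$$B_n=\{m\in\Z^d:|m|^2\le n\},\qquad M_nf(x)=\frac1{|B_n|}\sum_{m\in B_n}f(x-m).$$
Every centered lattice ball of radius at least $1$ is one of the $B_n$. In the 1990s Stein asked whether $\sup_n|M_nf|$ has a dimension-free bound on $\ell^2(\Z^d)$. Dyadic radii were treated in \cite{BMSW3}, large radii in \cite{BMSW4}, and small radii in \cite{NW}. In 2026 Hormozi, Niksi\'nski and Wr\'obel \cite{HNW} answered the question affirmatively for all $1<p<\infty$; see also Jin and Su \cite{JS}.

On $\Z^d$, dimension-free variational and jump inequalities are known for cubes when $3/2<p<4$ \cite{BMSW2,MSZ2}, and for normalized Gaussians \cite{MSW2}. For spherical means on the hypercube, {\L}y\.zwa \cite{L} obtained both dimension dependence and dimension-free $\ell^2$ estimates for variation seminorms. For the full family of Euclidean balls the problem has, to our knowledge, remained open even for $p=2$.

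A simple example shows that \eqref{cont} cannot carry over unchanged. Put
$$\chi(x)=(-1)^{x_1+\dots+x_d}=(-1)^{|x|^2},\qquad \mu_n=\frac1{|B_n|}\sum_{m\in B_n}\chi(m),$$
so that $M_n\chi=\mu_n\chi$. If $n$ is fixed and $d\to\infty$, then $|B_n|\sim(2d)^n/n!$. Thus almost all of $B_n$ lies on the sphere $|m|^2=n$, and $\mu_n\to(-1)^n$. Truncations of $\chi$ now show that $\cV_{p,r}(M_n:n\in\N)\to\infty$.

This leaves two questions: whether parity is the only obstruction, and how fast the constants grow. For $\epsilon\in\{0,1\}$ let $M_n^\epsilon$ be the average over
$$B_n^\epsilon=\{m\in B_n:\chi(m)=(-1)^\epsilon\}.$$
The sets $B_n^0$ are the balls of the checkerboard lattice.

\begin{theorem}\label{free}
Let $1<p<\infty$ and $2<r<\infty$. For all $d\ge1$ and $\epsilon\in\{0,1\}$,
$$\cJ_p(M_n^\epsilon:n\in\N)\le C_p,\qquad \cV_{p,r}(M_n^\epsilon:n\in\N)\le C_{p,r}.$$
\end{theorem}

For the balls themselves, and for an arbitrary set of radii, the single function $\chi$ decides the size of the constants.

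\begin{theorem}\label{sets}
Let $1<p<\infty$, $2<r<\infty$, $d\ge1$ and $\I\subset\N$. Put
$$v_r(\I)=V^r(\mu_n:n\in\I),\qquad j(\I)=\sup_{\lambda>0}\lambda\,\cN_\lambda(\mu_n:n\in\I)^{1/2}.$$
Then
\begin{gather*}
v_r(\I)\le\cV_{p,r}(M_n:n\in\I)\le C_{p,r}\big(1+v_r(\I)\big),\\
j(\I)\le\cJ_p(M_n:n\in\I)\le C_p\big(1+j(\I)\big).
\end{gather*}
If all elements of $\I$ have the same parity, then $v_r(\I)$ and $j(\I)$ are bounded by an absolute constant, so both estimates are dimension-free.
\end{theorem}

For the set of all radii, let $\theta(\tau)=\sum_{m\in\Z}e^{-\tau m^2}$ and
$$\kappa_r=2\Big(\int_0^\infty\tanh^r(\tau/2)\,(\log\theta)''(\tau)\,d\tau\Big)^{1/r}.$$

\begin{theorem}\label{sharp}
Let $1<p<\infty$ and $2<r<\infty$. With an absolute constant $c>0$, for all $d\ge1$,
\begin{gather*}
c\,d^{1/r}\le\cV_{p,r}(M_n:n\in\N)\le C_{p,r}\,d^{1/r},\\
c\,d^{1/2}\le\cJ_p(M_n:n\in\N)\le C_p\,d^{1/2}.
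\end{gather*}
If moreover $p\ge r$, then
$$\cV_{p,r}(M_n:n\in\N)=\kappa_r\,d^{1/r}+O_{p,r}(1).$$
\end{theorem}

\begin{remark}
Since $M_n$ is a convex combination of $M_n^0$ and $M_n^1$, Theorem \ref{free} contains the maximal theorem for balls of \cite{HNW,JS}. That theorem is not used in our proofs. By Calder\'on's transference principle, all the upper bounds above also hold for the corresponding ergodic averages of $d$ commuting invertible measure-preserving transformations.
\end{remark}

\begin{remark}
We do not treat $p=1$. For the jump inequality, and for the variation when $p<r$, we determine the order of growth but not the leading constant.
\end{remark}

The method comes from the work of Shao, Tang and Xu \cite{STX} on the discrete Riesz transforms. They write $|x|^{-d-1}$ as a superposition of Gaussians, so that the multiplier becomes an integral of a product of $d$ one-dimensional theta series. These series are estimated by Poisson summation when the parameter is small and by their first terms when it is large. A single frequency then gives the matching lower bound.

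The indicator of a ball is a superposition of Gaussians with complex parameter. For an integer $n\ge0$ let $C_n=\{x\in\Z^d:|x|^2\le n,\ |x|^2\equiv n \bmod 2\}$. Then for every $\tau>0$
\begin{equation}\label{key}
\mathbf 1_{C_n}(x)=\frac{1+(-1)^n\chi(x)}{2\pi}\int_{-\pi/2}^{\pi/2}\frac{e^{w(n-|x|^2)}}{1-e^{-2w}}\,dy,\qquad w=\tau+iy,
\end{equation}
as one sees by expanding $(1-e^{-2w})^{-1}$ in a geometric series. Because of the product structure, all of this integral except a short arc is exponentially small in $\min(n,d)$. On the short arc we prove a dimension-free square function estimate for complex Gaussians, and Cauchy's formula turns it into a bound for the $2$-variation. This covers all $n$ up to any fixed power of $d$. Beyond that range we compare with \eqref{cont}.

Several other ingredients have a history. Theta functions and saddle points were used to count lattice points in high dimensions by Mazo and Odlyzko \cite{MO}, and in connection with Stein's question in \cite{NW}. Discrete Gaussians with real parameter are the subject of \cite{MSW2}. The special role of parity is familiar from \cite{HKS,MSW1}. The bootstrap in Lemma \ref{square} is that of \cite{NSW,DR,C}, and the passage to complex parameters follows Stein's treatment of semigroups \cite{S1}.

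Theorem \ref{free} is proved in Section 2, and Theorems \ref{sets} and \ref{sharp} in Section 3. Section 4 contains the two one-dimensional estimates for theta series on which the proofs rest.

\section{The dimension-free estimate}

Fix $1<p<\infty$. In Sections 2 and 3, implicit constants and the constant $c>0$ may depend on $p$ and $r$, but never on $d$ or $n$. By Fatou's lemma it suffices to consider finitely supported $f$.

Since $\lambda\cN_\lambda^{1/2}\le V^2$ and $\cN_\lambda(a_n+b_n)\le\cN_{\lambda/2}(a_n)+\cN_{\lambda/2}(b_n)$, we have
\begin{equation}\label{elem}
\cJ_p(T_n)\le\cV_{p,2}(T_n),\qquad \cJ_p(T_n+T_n')\le2\cJ_p(T_n)+2\cJ_p(T_n').
\end{equation}
A nondecreasing change of index does not increase $\cN_\lambda$ or $V^r$. By writing $T_n=T_{\min(n,m)}+T_{\max(n,m)}-T_m$, we may therefore treat the ranges $n\le m$ and $n\ge m$ separately.

Let $\Lambda(\xi)=\sum_{j=1}^d\sin^2\pi\xi_j$. For $k\in\Z$ let $P_k$ be the operator on $\Z^d$ with multiplier $\exp(-e^k\Lambda(\xi))$, and put $\Pi_k=P_k-P_{k+1}$. The $P_k$ belong to the discrete heat semigroup, which is a symmetric diffusion semigroup. Besides \eqref{cont}, we quote the following results.

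\begin{lemma}[\cite{S1,MSZ1}]\label{known}
For $1<p<\infty$ and $r>2$, with constants independent of $d$,
\begin{gather}
\big\|\sup_k|P_kf|\big\|_p+\Big\|\Big(\sum_k|\Pi_kf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,\label{LP}\\
\cJ_p(P_k:k\in\Z)\lesssim1,\label{heat}
\end{gather}
and for every sequence of functions $f_n$ on $\Z^d$,
\begin{equation}\label{JV}
\|V^r(f_n)\|_{\ell^{p,\infty}}\lesssim\sup_{\lambda>0}\|\lambda\,\cN_\lambda(f_n)^{1/2}\|_p .
\end{equation}
\end{lemma}

Here \eqref{LP} follows from the maximal and $g$-function theorems of \cite{S1}. Inequality \eqref{heat} is a case of the jump inequality for doubly stochastic operators in \cite{MSZ1}, and \eqref{JV} is also proved there. The jump count used in \cite{MSZ1,MSZ2} differs slightly from ours, but this affects only absolute constants; see \cite{JSW}.

For $\re w>0$ and $\xi\in\R$ write
$$\theta(w,\xi)=\sum_{m\in\Z}e^{-wm^2+2\pi im\xi},\qquad\theta(w)=\theta(w,0),$$
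and let $\psi=\log\theta$ be the principal logarithm where $\re\theta>0$. To each $\tau>0$ we attach the numbers
\begin{equation}\label{param}
t=\frac1{e^\tau-1},\qquad \rho=1-e^{-\tau}=\frac1{1+t},\qquad \nu=de^{-\tau}=\frac{t\,d}{1+t}.
\end{equation}
Throughout, $\delta\le1/4$ is the absolute constant of Lemma \ref{near}.

\subsection{Complex Gaussians}
For $z=a+ib$ with $|b|\le\delta/2$, put $w(z)=\log(1+e^{-z})$. Let $G_z$ be convolution with
$$\theta(w(z))^{-d}e^{-w(z)|x|^2},\qquad x\in\Z^d.$$
For $\tau=w(a)$ we have $t=e^a$ and $|w'(z)|=|1+e^z|^{-1}\le\sqrt2\rho$. Hence $|w(z)-\tau|\le\delta\rho$, and Lemma \ref{near} applies. So $G_z$ is well defined and holomorphic in $z$, and its multiplier $\widehat G_z(\xi)=\prod_j\theta(w(z),\xi_j)/\theta(w(z))$ satisfies
$$|\widehat G_z|\le\exp(-e^a\Lambda/4),\qquad|1-\widehat G_z|\lesssim e^a\Lambda .$$
With $h(s)=\min(s,1/s)$, it follows that
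\begin{equation}\label{mult}
|\widehat G_{k+z}-\widehat P_k|+|\widehat\Pi_k|\lesssim h(e^k\Lambda),\qquad 0\le\re z\le1,\quad|\im z|\le\delta/2 .
\end{equation}

\begin{lemma}\label{square}
There is $\eta=\eta(p)\in(0,\delta/4]$ such that
\begin{equation}\label{sq}
\Big\|\Big(\sum_{k\in\Z}|G_{k+z}f-P_kf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p
\end{equation}
whenever $-1\le\re z\le2$ and $|\im z|\le2\eta$.
\end{lemma}

\begin{proof}
First let $z\in[0,1]$ and $E_k=G_{k+z}-P_k$. Both $G_{k+z}$ and $P_k$ are then convolutions with symmetric probability measures. Let $\mathcal P$ be the set of exponents for which \eqref{sq} holds uniformly in $d$ and $z\in[0,1]$. By \eqref{mult}, $2\in\mathcal P$.

Suppose that $q\in\mathcal P$ and $1<q\le2$. For a sequence $(f_k)$ with $f^*=\sup_k|f_k|$, positivity gives
$$\sup_k|E_kf_k|\le\sup_k|E_kf^*|+2\sup_kP_kf^*.$$
Thus $(f_k)\mapsto(E_kf_k)$ is bounded on $\ell^q(\ell^\infty)$. It is trivially bounded on $\ell^1(\ell^1)$. By interpolation it is bounded on $\ell^u(\ell^2)$, where $u'=2q'$, and by duality also on $\ell^{u'}(\ell^2)$. By \eqref{LP}, the operators
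$$f\mapsto\Big(\sum_k|E_k\Pi_{k+l}f|^2\Big)^{1/2},\qquad l\in\Z,$$
are therefore uniformly bounded on $\ell^u$ and $\ell^{u'}$. Their norms on $\ell^2$ are $O(e^{-|l|/2})$, by \eqref{mult} and the inequality $h(s)h(e^ls)\le e^{-|l|}$. We interpolate and sum over $l$, using $\sum_l\Pi_{k+l}f=f$. This gives $(u,u')\subset\mathcal P$. Since $u'=2q'$, iteration yields $(1,\infty)\subset\mathcal P$.

Now put $\mathcal S_zf=(G_{k+z}f-P_kf)_{k\in\Z}$. If $z=l+z'$ with $l\in\Z$ and $0\le\re z'<1$, then
$$G_{k+z}-P_k=(G_{k+l+z'}-P_{k+l})+(P_{k+l}-P_k),$$
and the last bracket is a sum of $|l|$ operators $\pm\Pi_{k+j}$. Hence
$$\|\mathcal S_z\|_{\ell^q\to\ell^q(\ell^2)}\le C_q(1+|\re z|)$$
in two cases: for $z$ real and any $1<q<\infty$, and for $|\im z|\le\delta/2$ and $q=2$.

Choose $q\in(1,\infty)$ and $\vartheta\in(0,1)$ with $1/p=(1-\vartheta)/q+\vartheta/2$. Stein's interpolation theorem bounds $e^{-z^2}\mathcal S_z:\ell^p\to\ell^p(\ell^2)$ on the lines $\im z=\pm\vartheta\delta/2$. The three lines theorem extends the bound to the strip between them. We take $\eta=\vartheta\delta/4$.
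\end{proof}

\subsection{Small radii}
Put $R_*=\lceil10d^{3p'}\rceil$ and $n_*=R_*^2$. In this subsection we treat $n\le n_*$.

For $a\in\R$ let $\tau=\log(1+e^{-a})$, and let $t,\rho,\nu$ be given by \eqref{param}. Then $\nu$ increases with $a$, and
\begin{equation}\label{der}
\partial_a\tau=-\rho,\qquad|\partial_a\rho|\le\rho .
\end{equation}
For real $v$ write
$$w=\tau+i\rho v,\qquad b(a,v)=\frac{1-e^{-2\tau}}{1-e^{-2w}}.$$
For $|v|\le\eta$ put $\Phi(a,v)=\psi(w)-\psi(\tau)-i\rho v\psi'(\tau)$, and define
$$Z(a)=\int_{-\eta}^\eta e^{d\Phi}b\,dv,\qquad W(a,v)=\frac{e^{d\Phi}b}{Z(a)}.$$

\begin{lemma}\label{weight}
There is $\nu_0=\nu_0(p)\ge1$ such that, for $\nu\ge\nu_0$ and $|v|\le\eta$,
$$|Z(a)|\approx\nu^{-1/2},\qquad|W(a,v)|+|\partial_aW(a,v)|\lesssim\nu^{1/2}e^{-c\nu v^2}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{near}, $|\psi(\zeta)-\psi(\tau)|\le e^{-\tau}$ for $|\zeta-\tau|\le\delta\rho$. Cauchy's estimates give
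$$|\psi^{(j)}(\zeta)|\lesssim e^{-\tau}\rho^{-j},\qquad|\zeta-\tau|\le\delta\rho/2,\quad j=2,3.$$
Since $\Phi=-\rho^2v^2\int_0^1(1-s)\psi''(\tau+is\rho v)\,ds$, these bounds and \eqref{der} imply
$$d\Phi=-\tfrac12\sigma^2v^2+O(\nu|v|^3),\qquad d\,|\partial_a\Phi|\lesssim\nu v^2,$$
where $\sigma^2=d\rho^2\psi''(\tau)\lesssim\nu$. By Lemma \ref{far}, $\sigma^2\gtrsim\nu$ and $|e^{d\Phi}|\le e^{-c\nu v^2}$.

Next, $|e^{2w}-1|\ge e^{2\tau}-1\ge2\rho$. This gives $|b|\le1$ and $|b-1|\le|v|$ for all real $v$, and $|\partial_ab|\lesssim1$ for $|v|\le\eta$. Consequently
$$|e^{d\Phi}b-e^{-\sigma^2v^2/2}|\lesssim(\nu|v|^3+|v|)e^{-c\nu v^2},$$
and so $Z=\int_{-\eta}^\eta e^{-\sigma^2v^2/2}dv+O(1/\nu)$. Hence $|Z|\approx\nu^{-1/2}$ for large $\nu$.

Finally, $|\partial_a(e^{d\Phi}b)|\lesssim(1+\nu v^2)e^{-c\nu v^2}$, so $|Z'(a)|\lesssim\nu^{-1/2}$. The quotient rule finishes the proof.
\end{proof}

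Let $z(a,v)=-\log(e^w-1)$, with the continuous branch for which $z(a,0)=a$. Then $G_{z(a,v)}$ has kernel $\theta(w)^{-d}e^{-w|x|^2}$. Since $|1-e^{-w}|\ge\rho$,
\begin{equation}\label{zav}
|z(a,v)-a|\le\eta,\qquad|\partial_az(a,v)|\le2\qquad(|v|\le\eta).
\end{equation}
The short arc in \eqref{key} will produce the operators
$$A_a=\int_{-\eta}^\eta W(a,v)\,G_{z(a,v)}\,dv .$$

\begin{lemma}\label{main}
Let $\mathbb A$ be the set of $a\in\R$ with $\nu\ge\nu_0$. Then $\cJ_p(A_a:a\in\mathbb A)\lesssim1$.
\end{lemma}

\begin{proof}
The set $\mathbb A$ is a half-line or empty. Let $\Gamma$ be the boundary of the rectangle $-1\le\re z\le2$, $|\im z|\le2\eta$, and put
$$H_k(x)=\int_\Gamma|G_{k+z}f(x)-P_kf(x)|\,|dz| .$$
Lemma \ref{square} and Minkowski's inequality give $\|(\sum_kH_k^2)^{1/2}\|_p\lesssim\|f\|_p$.

Fix $x$. The function $F_k(z)=G_zf(x)-P_kf(x)$ is holomorphic. If $a\in[k,k+1)\cap\mathbb A$, then by \eqref{zav} the point $z(a,v)$ lies inside $k+\Gamma$, at distance at least $\eta$ from it. By Cauchy's formula, $|F_k|+|F_k'|\lesssim H_k(x)$ at this point. Since $\int W\,dv=1$,
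$$\varphi(a):=A_af(x)-P_{\lfloor a\rfloor}f(x)=\int_{-\eta}^\eta W(a,v)F_k(z(a,v))\,dv .$$
Lemma \ref{weight} and \eqref{zav} now show that $|\varphi|+|\varphi'|\lesssim H_k(x)$ on $[k,k+1)\cap\mathbb A$.

An increasing sequence enters and leaves each interval $[k,k+1)$ at most once. Therefore $V^2(\varphi(a):a\in\mathbb A)^2\lesssim\sum_kH_k(x)^2$, and so $\cV_{p,2}(A_a-P_{\lfloor a\rfloor}:a\in\mathbb A)\lesssim1$. The lemma follows from \eqref{elem} and \eqref{heat}.
\end{proof}

By Lemmas \ref{near} and \ref{far}, $-\psi'(\tau)\approx t$ and $\psi''>0$. So for every $n\in\N$ there is a unique $\tau_n>0$ with
$$-d\,\psi'(\tau_n)=n.$$
Denote the associated parameters by $a_n,t_n,\rho_n,\nu_n$. The sequence $a_n$ is increasing, and
\begin{equation}\label{saddle}
t_n\approx\frac nd,\qquad\rho_n\approx\frac d{d+n},\qquad\nu_n\approx\min(n,d).
\end{equation}
Call $n\le n_*$ \emph{regular} if $\nu_n\ge\nu_0$. Since $n_*\lesssim d^{6p'}$, the remaining $n\le n_*$ form an initial segment of length $O(1)$, and for each $c>0$
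\begin{equation}\label{sum}
\sum_{n\le n_*}e^{-c\nu_n}\lesssim1 .
\end{equation}

Let $D_n$ be the average over $C_n$. For a convolution operator $T$ put $T^\sharp f=\chi T(\chi f)$; this multiplies the kernel of $T$ by $\chi$. Finally, let
$$\Omega(a)=\int_{-\eta}^\eta W(a,v)e^{-w}\,dv .$$

\begin{lemma}\label{approx}
If $\nu_0(p)$ is large enough, then for every regular $n$
$$\big\|D_n-A_{a_n}-(-1)^nA_{a_n}^\sharp\big\|_{\ell^p\to\ell^p}+\Big|\frac{|C_{n-1}|}{|C_n|}-\Omega(a_n)\Big|\lesssim e^{-c\nu_n}.$$
\end{lemma}

\begin{proof}
We drop the subscript $n$ from the parameters. For $j\in\{0,1\}$ apply \eqref{key} to $C_{n-j}$, with the same $\tau$ in both cases, and substitute $y=\rho v$. By the choice of $\tau$ we have $e^{i\rho vn}\theta(w)^d=\theta(\tau)^de^{d\Phi}$ for $|v|\le\eta$. Hence
\begin{equation}\label{split}
\mathbf 1_{C_{n-j}}=Y\big(1+(-1)^{n-j}\chi\big)(k_j+r_j),\qquad Y=\frac{\rho\,e^{\tau n}\theta(\tau)^dZ}{2\pi(1-e^{-2\tau})},
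\end{equation}
where
\begin{align*}
k_j(x)&=\int_{|v|\le\eta}We^{-jw}\,\frac{e^{-w|x|^2}}{\theta(w)^d}\,dv,\\
r_j(x)&=\frac1Z\int_{\eta<|v|\le\pi/(2\rho)}e^{i\rho vn-jw}\,b\,\frac{e^{-w|x|^2}}{\theta(\tau)^d}\,dv .
\end{align*}
Here $k_0$ is the kernel of $A_a$.

Clearly $\|r_j\|_1\lesssim\nu^{1/2}\rho^{-1}$. The Fourier transform of $e^{-w|x|^2}$ is $\prod_l\theta(w,\xi_l)$, so Lemma \ref{far} gives
$$\|\widehat r_j\|_\infty\lesssim\nu^{1/2}\rho^{-1}e^{-c\nu}.$$
By \eqref{saddle}, $\rho^{-1}\lesssim1$ if $n\le d$, and $\rho^{-1}\lesssim d^{6p'}\lesssim\nu^{6p'}$ if $d<n\le n_*$. With a smaller $c$, the Riesz--Thorin theorem therefore yields
\begin{equation}\label{rem}
\|\widehat r_j\|_\infty\lesssim e^{-c\nu},\qquad\|r_j*f\|_p\lesssim e^{-c\nu}\|f\|_p .
\end{equation}

We have $\sum_xk_0(x)=1$ and $\sum_xk_1(x)=\Omega(a)=O(1)$. Lemma \ref{near} with $\xi=1/2$ gives $|\sum_x\chi(x)k_j(x)|\lesssim e^{-td/4}\le e^{-\nu/4}$. Summing \eqref{split} over $x$, we obtain
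$$|C_n|=Y\big(1+O(e^{-c\nu})\big),\qquad|C_{n-1}|=Y\big(\Omega(a)+O(e^{-c\nu})\big).$$
For large $\nu_0$ this proves the estimate for $|C_{n-1}|/|C_n|$.

By \eqref{split} and \eqref{rem}, the operator $Y^{-1}|C_n|D_n$ differs from $A_a+(-1)^nA_a^\sharp$ by $O(e^{-c\nu})$ in norm. It also differs from the contraction $D_n$ by $O(e^{-c\nu})$.
\end{proof}

Now $M_n^\epsilon=D_{n'}$, where $n'\in\{n-1,n\}$ and $n'\equiv\epsilon\bmod2$. Along regular indices of parity $\epsilon$ the sign in Lemma \ref{approx} is constant, and the errors are summable by \eqref{sum}. The families $(A_a)$ and $(A_a^\sharp)$ have the same constant $\cJ_p$. The other indices contribute only $O(1)$ contractions. Thus Lemma \ref{main} and \eqref{elem} give
\begin{equation}\label{small}
\cJ_p(M_n^\epsilon:n\le n_*)\lesssim1 .
\end{equation}

\subsection{Large radii}

\begin{lemma}\label{large}
We have $\cJ_p(M_n^\epsilon:n\ge n_*)\lesssim1$ and $V^2(\mu_n:n\ge n_*)\lesssim1$. Moreover, $\mu_n\to0$ as $n\to\infty$.
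\end{lemma}

\begin{proof}
Let $Q=[-1/2,1/2)^d$ and $R=\sqrt n\ge R_*$. The translates of $Q\cup(Q+(1,0,\dots,0))$ by the lattice points of one parity tile $\R^d$. Hence $\vol(R-2\sqrt d)\le2|B_n^\epsilon|\le\vol(R+2\sqrt d)$, and so
\begin{equation}\label{count}
2|B_n^\epsilon|=\vol(R)\big(1+O(d^{3/2}/R)\big),\qquad |B_n^\epsilon|\approx\vol(R).
\end{equation}

Let $F$ and $F^\sharp$ be the functions on $\R^d$ equal to $f(m)$ and $\chi(m)f(m)$, respectively, on $m+Q$. For $x\in\Z^d$ and $s\in Q$ we have $\cM_RF(x+s)=k_{n,s}*f(x)$, with the probability kernel
$$k_{n,s}(m)=\frac{|\{y\in Q:|m+s-y|\le R\}|}{\vol(R)} .$$
Put $e_{n,s}=|B_n^\epsilon|^{-1}\mathbf 1_{B_n^\epsilon}-(1+(-1)^\epsilon\chi)k_{n,s}$. Then
\begin{equation}\label{compare}
M_n^\epsilon f(x)=\cM_RF(x+s)+(-1)^\epsilon\chi(x)\cM_RF^\sharp(x+s)+e_{n,s}*f(x).
\end{equation}
We bound the supremum and the $1$-variation of the last term on each block $I_l=\{n:R_l\le\sqrt n\le2R_l\}$, where $R_l=2^lR_*$ and $l\ge0$.

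The kernel $k_{n,s}$ equals $1/\vol(R)$ for $|m|\le R-\sqrt d$ and vanishes for $|m|>R+\sqrt d$. If $j\le R<j+1$ with $j\in\N$, then \eqref{count} gives
$$|e_{n,s}(m)|\lesssim h_j(m):=\frac1{\vol(j)}\Big(\mathbf 1_{||m|-j|\le2\sqrt d}+\frac{d^{3/2}}j\mathbf 1_{|m|\le j}\Big).$$
Comparing lattice points with unit cubes, we get $\|h_j\|_1\lesssim d^{3/2}/j$. Dominating the supremum over $j$ by the $\ell^p$ sum gives
\begin{equation}\label{supb}
\big\|\sup_{n\in I_l}|e_{n,s}*f|\big\|_p\lesssim d^{3/2}R_l^{-1/p'}\|f\|_p\le d^{-1}2^{-l/p'}\|f\|_p .
\end{equation}

For nonzero summable functions $0\le\phi_1\le\phi_2$ one has
$$\Big\|\frac{\phi_2}{\|\phi_2\|_1}-\frac{\phi_1}{\|\phi_1\|_1}\Big\|_1\le2\Big(1-\frac{\|\phi_1\|_1}{\|\phi_2\|_1}\Big)\le2\log\frac{\|\phi_2\|_1}{\|\phi_1\|_1}.$$
This applies to consecutive kernels of $M_n^\epsilon$, to those of $M_n$, and to $k_{n,s}$. In each case the logarithms add up to $O(d)$ over $I_l$, by \eqref{count}. Therefore
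\begin{equation}\label{V1}
\|V^1(e_{n,s}*f:n\in I_l)\|_p\lesssim d\,\|f\|_p,\qquad V^1(\mu_n:n\in I_l)\lesssim d .
\end{equation}

Now use the inequality $V^2(a_n)^2\le2V^1(a_n)\sup|a_n|$. With \eqref{supb}, \eqref{V1} and the Cauchy--Schwarz inequality it gives
$$\|V^2(e_{n,s}*f:n\in I_l)\|_p\lesssim2^{-l/(2p')}\|f\|_p .$$
Consecutive blocks share an endpoint, so $\|V^2(e_{n,s}*f:n\ge n_*)\|_p\lesssim\|f\|_p$, uniformly in $s$.

The number of $\lambda$-jumps on the left of \eqref{compare} is at most the sum of the numbers of $\lambda/3$-jumps of the three terms on the right. Taking norms in $L^p(\Z^d\times Q)$ and applying \eqref{cont} proves the first assertion.

By \eqref{count}, $|\mu_n|\lesssim d^{3/2}/R_l\le d^{-1}2^{-l}$ on $I_l$. Together with \eqref{V1}, this gives the other two assertions in the same way.
\end{proof}

The jump inequality of Theorem \ref{free} follows from \eqref{small} and Lemma \ref{large}. Since it holds for all $1<p<\infty$, the variational inequality follows from \eqref{JV} and Marcinkiewicz interpolation. This proves Theorem \ref{free}.

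\section{The variational and jump estimates}

We first describe the sequence $\mu_n$. In this section $n_*$, $\nu_0$ and $\Omega$ are those of Section 2 for the exponent $2$. Put $\beta_n=(-1)^n\mu_n$ and
\begin{equation}\label{gamma}
\gamma_n=\tanh\frac{\tau_n}2=\frac1{1+2t_n}\approx\frac d{d+n}.
\end{equation}

\begin{lemma}\label{bias}
With absolute implicit constants,
\begin{equation}\label{bias1}
V^1(\beta_n:n\le n_*)\lesssim1,\qquad\sum_{n\le n_*}|\beta_n-\gamma_n|^2\lesssim1 .
\end{equation}
For every $2\le r<\infty$ the number $\kappa_r$ is finite, and
\begin{equation}\label{bias2}
2\Big(\sum_{n\le n_*}|\beta_n|^r\Big)^{1/r}=\kappa_r\,d^{1/r}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
The ball $B_n$ is the disjoint union of $C_n$ and $C_{n-1}$. With $\omega_n=|C_{n-1}|/|C_n|$ we thus have
$$\beta_n=\frac{1-\omega_n}{1+\omega_n},\qquad\gamma_n=\frac{1-e^{-\tau_n}}{1+e^{-\tau_n}}.$$
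The map $\omega\mapsto(1-\omega)/(1+\omega)$ is Lipschitz on $[0,\infty)$. Since $|\beta_n|\le1$ and $\gamma_n\le1$, the indices that are not regular contribute $O(1)$ to \eqref{bias1}.

We have $|e^{-w}-e^{-\tau}|\le\rho e^{-\tau}|v|$ and $|\partial_ae^{-w}|\le2\rho e^{-\tau}$. Also $\int W\,dv=1$ and $\int\partial_aW\,dv=0$. Lemma \ref{weight} therefore gives, for $a\in\mathbb A$,
$$|\Omega'(a)|\lesssim\rho e^{-\tau},\qquad|\Omega(a)-e^{-\tau}|\lesssim\rho e^{-\tau}\nu^{-1/2}\le\rho\,d^{-1/2}.$$
By \eqref{der}, $\int_\R\rho e^{-\tau}da=1$, and by \eqref{saddle}, $\sum_n\rho_n^2\lesssim d$. Both parts of \eqref{bias1} now follow from Lemma \ref{approx} and \eqref{sum}.

Define a function $\gamma$ on $(0,\infty)$ by $\gamma(-\psi'(\tau))=\tanh(\tau/2)$. It is decreasing, at most $1$, and comparable to $(1+x)^{-1}$. Since $\gamma_n=\gamma(n/d)$,
$$\sum_{n\ge1}\gamma_n^r=d\int_0^\infty\gamma(x)^r\,dx+O(1)=d\,(\kappa_r/2)^r+O(1).$$
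Moreover $\sum_{n>n_*}\gamma_n^2\lesssim d^2/n_*\le1$. The $\ell^r$ norm is dominated by the $\ell^2$ norm, so \eqref{bias2} follows from \eqref{bias1}.
\end{proof}

\subsection{Upper bound}
Put $U_n=(M_n^0+M_n^1)/2$ and $T_n=(M_n^0-M_n^1)/2$. Since $|B_n^0|/|B_n|=(1+\mu_n)/2$,
\begin{equation}\label{dec}
M_n=U_n+\mu_nT_n .
\end{equation}
By Theorem \ref{free}, the families $(U_n)$ and $(T_n)$ satisfy dimension-free variational and jump inequalities. In particular, $T^*f=\sup_n|T_nf|\le|T_1f|+V^3(T_nf)$ satisfies $\|T^*f\|_p\lesssim\|f\|_p$.

For any $m,n$ we have $|\mu_nT_nf-\mu_mT_mf|\le|T_nf-T_mf|+|\mu_n-\mu_m|T^*f$. With all indices restricted to $\I$, it follows that
\begin{gather}
V^r(\mu_nT_nf)\le V^r(T_nf)+v_r(\I)\,T^*f,\label{prod}\\
\lambda\,\cN_\lambda(\mu_nT_nf)^{1/2}\le\lambda\,\cN_{\lambda/2}(T_nf)^{1/2}+2j(\I)\,T^*f.\notag
\end{gather}
These inequalities and \eqref{dec} give the upper bounds in Theorem \ref{sets}.

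If the elements of $\I$ have the same parity, then by Lemmas \ref{large} and \ref{bias}
$$V^2(\mu_n:n\in\I)\le V^1(\beta_n:n\le n_*)+2+V^2(\mu_n:n\ge n_*)\lesssim1 .$$
The left side dominates $v_r(\I)$ and $j(\I)$, which proves the last statement of Theorem \ref{sets}.

For $\I=\N$ we use $V^r(a_n)\le2(\sum|a_n|^r)^{1/r}$ in the range $n\le n_*$. The same two lemmas give $V^r(\mu_n:n\in\N)\lesssim d^{1/r}$ for every $r\ge2$, and in particular $j(\N)\lesssim d^{1/2}$. This proves the first two upper bounds in Theorem \ref{sharp}.

Now let $p\ge r$. By \eqref{dec},
$$V^r(M_nf)\le V^r(U_nf)+V^r(\mu_nT_nf:n\ge n_*)+2\Big(\sum_{n\le n_*}|\beta_n|^r|T_nf|^r\Big)^{1/r}.$$
The first two terms have $\ell^p$ norm $O(\|f\|_p)$, by Theorem \ref{free}, \eqref{prod} and Lemma \ref{large}. For the third we use the triangle inequality in $\ell^{p/r}$ and the fact that each $T_n$ is a contraction. By \eqref{bias2},
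$$\cV_{p,r}(M_n:n\in\N)\le\kappa_r\,d^{1/r}+O(1).$$

\subsection{Lower bound}
Let $\I'\subset\I$ be finite, and let $f_L=\chi\mathbf 1_{[-L,L]^d}$. Suppose that $x$ lies in this cube, at distance more than $\sqrt{\max\I'}$ from its boundary. Then $M_nf_L(x)=\mu_n\chi(x)$ for all $n\in\I'$. The proportion of such lattice points tends to $1$ as $L\to\infty$. Taking the supremum over $\I'$, we get
$$\cV_{p,r}(M_n:n\in\I)\ge v_r(\I),\qquad\cJ_p(M_n:n\in\I)\ge j(\I).$$
This completes the proof of Theorem \ref{sets}.

By \eqref{gamma} there is an absolute $\lambda_0\in(0,1/4)$ such that $\gamma_n\ge2\lambda_0$ for $n\le d$. By \eqref{bias1}, $\beta_n\ge\lambda_0$ for all but $O(1)$ of these $n$. Since $|\mu_{n+1}-\mu_n|=|\beta_{n+1}+\beta_n|$, we obtain $\cN_{\lambda_0}(\mu_n:n\in\N)\ge d-O(1)$.

There is always at least one $\lambda_0$-jump, because $\mu_1=(1-2d)/(1+2d)\le-1/3$ and $\mu_n\to0$. Hence $\cN_{\lambda_0}(\mu_n:n\in\N)\gtrsim d$ for every $d$. Consequently $v_r(\N)\ge c\,d^{1/r}$ and $j(\N)\ge c\,d^{1/2}$ with an absolute $c>0$.

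Finally, by Lemma \ref{bias},
\begin{align*}
v_r(\N)&\ge\Big(\sum_{n<n_*}|\beta_{n+1}+\beta_n|^r\Big)^{1/r}\\
&\ge2\Big(\sum_{n<n_*}|\beta_n|^r\Big)^{1/r}-V^1(\beta_n:n\le n_*)\ge\kappa_r\,d^{1/r}-O(1).
\end{align*}
This completes the proof of Theorem \ref{sharp}.

\section{Appendix}

All constants in this section are absolute. The numbers $t$ and $\rho$ are given by \eqref{param}. Note that $\rho t=e^{-\tau}$, $t\le1/\tau$, and $\rho\le\min(1,\tau)\lesssim\rho$.

\begin{lemma}\label{near}
There is $\delta\in(0,1/4]$ with the following property. Let $\tau>0$, $|w-\tau|\le\delta\rho$, $\xi\in\R$ and $u=t\sin^2\pi\xi$. Then
$$\Big|\frac{\theta(w)}{\theta(\tau)}-1\Big|\le\frac{e^{-\tau}}2,\qquad\Big|\frac{\theta(w,\xi)}{\theta(w)}\Big|\le e^{-u/4},\qquad\Big|1-\frac{\theta(w,\xi)}{\theta(w)}\Big|\lesssim u .$$
Moreover, $-\psi'(\tau)\approx t$.
\end{lemma}

\begin{proof}
Poisson summation gives, for $\re w>0$,
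\begin{equation}\label{poisson}
\theta(w,\xi)=\sqrt{\frac\pi w}\sum_{k\in\Z}e^{-\pi^2(\xi-k)^2/w}.
\end{equation}
In particular $\theta(\tau)\approx\max(1,\tau^{-1/2})$.

Let $X$ be a random integer which equals $m$ with probability $e^{-\tau m^2}/\theta(\tau)$. We claim that
\begin{equation}\label{moment}
\E\big[X^2(1+\rho X^2)e^{\rho X^2/2}\big]\lesssim t .
\end{equation}
For $\tau\le1$ the left side is $\lesssim\tau^{-1}\theta(\tau/4)/\theta(\tau)\lesssim t$. For $\tau\ge1$ it is at most $e^{1-\tau}\sum_mm^2(1+m^2)e^{-m^2/2}\lesssim t$.

Put $\zeta=w-\tau$, so that $|e^{-\zeta X^2}-1|\le\delta\rho X^2e^{\rho X^2/2}$. By \eqref{moment},
$$\theta(w)/\theta(\tau)=\E e^{-\zeta X^2}=1+O(\delta e^{-\tau}).$$
This is the first inequality when $\delta$ is small.

Write $g(w)=\theta(w,\xi)/\theta(w)$. Then
$$1-g(w)=\frac{\E[2\sin^2(\pi X\xi)\,e^{-\zeta X^2}]}{\E e^{-\zeta X^2}},\qquad\sin^2(\pi X\xi)\le X^2\sin^2\pi\xi .$$
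So \eqref{moment} gives the third inequality, and also
\begin{equation}\label{pert}
|g(w)-g(\tau)|\le C_1\delta u
\end{equation}
with $C_1$ independent of $\delta$.

Let $q=e^{-\tau}$, so that $\sum_{j\ge1}q^{2j-1}=t/(1+q)\ge t/2$. Jacobi's triple product formula gives
\begin{equation}\label{jacobi}
0<g(\tau)=\prod_{j\ge1}\Big(1-\frac{4q^{2j-1}\sin^2\pi\xi}{(1+q^{2j-1})^2}\Big)\le e^{-u/2}.
\end{equation}
Comparing the terms of second order at $\xi=0$ shows that $\E X^2\ge t/4$. With \eqref{moment}, this gives $-\psi'(\tau)=\E X^2\approx t$.

It remains to prove the second inequality. We may assume $|\xi|\le1/2$. If $u\ge1$, then $\tau\le1$. We also have $\re(1/w)\ge1/(2\tau)$ and $(\xi-k)^2\ge\xi^2+|k|(|k|-1)$. Thus \eqref{poisson} and $|\theta(w)|\ge\theta(\tau)/2$ yield
$$|g(w)|\le C_2e^{-\pi^2\xi^2/(2\tau)}\le C_2e^{-u/2},$$
with $C_2$ independent of $\delta$. This suffices when $u\ge K:=\max(1,4\log C_2)$.

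Now choose $\delta$ so small that $C_1\delta\le e^{-K/2}/4$. For $u\le K$, \eqref{pert} and \eqref{jacobi} give $|g(w)|\le e^{-u/2}(1+u/4)\le e^{-u/4}$.
\end{proof}

\begin{lemma}\label{far}
There is $c>0$ such that, for $\tau>0$, $|y|\le\pi/2$ and $\xi\in\R$,
$$|\theta(\tau+iy,\xi)|\le\theta(\tau)\exp\big(-c\,e^{-\tau}\min(1,y^2/\rho^2)\big).$$
Moreover, $\rho^2\psi''(\tau)\ge2ce^{-\tau}$.
\end{lemma}

\begin{proof}
Expand the square of the modulus as a sum over $m,m'$, and put $j=m-m'$, $k=m+m'$. The symmetries $j\mapsto-j$ and $k\mapsto-k$ give
$$|\theta(\tau+iy,\xi)|^2=\sum_{j\equiv k\bmod2}e^{-\tau(j^2+k^2)/2}\cos(yjk)\cos(2\pi\xi j).$$
Let $L=\lceil\tau^{-1/2}\rceil$ and $I=\{1,3,\dots,2L-1\}$. Then $\theta(\tau)^2\approx L^2\approx1/\rho$, and $e^{-\tau(j^2+k^2)/2}\gtrsim e^{-\tau}$ for $j,k\in I$. Since $1-|\cos\alpha|\ge\frac12\sin^2\alpha$,
\begin{equation}\label{deficit}
1-\frac{|\theta(\tau+iy,\xi)|^2}{\theta(\tau)^2}\gtrsim\frac{e^{-\tau}}L\sum_{j\in I}S(jy),\qquad S(\alpha)=\frac1L\sum_{k\in I}\sin^2k\alpha .
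\end{equation}

The function $S$ is even and $\pi$-periodic, and
$$S(\alpha)=\frac12-\frac{\sin4L\alpha}{4L\sin2\alpha}.$$
We bound it on $[0,\pi/2]$ in three ranges.
\begin{itemize}
\item If $\alpha\le\pi/(4L)$, then $\sin k\alpha\ge2k\alpha/\pi$ for $k\in I$, so $S(\alpha)\gtrsim L^2\alpha^2$.
\item If $\pi/(4L)\le\alpha\le\pi/2-\pi/(4L)$, then $\sin2\alpha\ge1/L$, so $S(\alpha)\ge1/4$.
\item If $\alpha\ge\pi/2-\pi/(4L)$, then $\sin4L\alpha\le0$, so $S(\alpha)\ge1/2$.
\end{itemize}
Hence $S(\alpha)\gtrsim\min(1,L^2\sin^2\alpha)$ for all real $\alpha$.

If $|y|\le\pi/(4L)$, then $S(jy)\gtrsim\min(1,L^4y^2)$ for those $j\in I$ with $j\ge L$, and these make up at least half of $I$. If $\pi/(4L)<|y|\le\pi/2$, then $S(jy)\gtrsim\sin^2jy$, so $L^{-1}\sum_{j\in I}S(jy)\gtrsim S(y)\ge1/4$.

In both cases the right side of \eqref{deficit} is $\gtrsim e^{-\tau}\min(1,y^2/\rho^2)$. The first assertion follows, since $\sqrt{1-x}\le e^{-x/2}$. For the second, take $\xi=0$ and compare the terms of second order at $y=0$.
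\end{proof}

\begin{thebibliography}{BMSW4}

\bibitem[BMSW1]{BMSW1} J. Bourgain, M. Mirek, E. M. Stein and B. Wr\'obel, \emph{On dimension-free variational inequalities for averaging operators in $\R^d$}, Geom. Funct. Anal. 28 (2018).

\bibitem[BMSW2]{BMSW2} \bysame, \emph{Dimension-free estimates for discrete Hardy--Littlewood averaging operators over the cubes in $\Z^d$}, Amer. J. Math. 141 (2019).

\bibitem[BMSW3]{BMSW3} \bysame, \emph{On discrete Hardy--Littlewood maximal functions over the balls in $\Z^d$: dimension-free estimates}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2256, Springer, 2020.

\bibitem[BMSW4]{BMSW4} \bysame, \emph{On the Hardy--Littlewood maximal functions in high dimensions: continuous and discrete perspective}, in Geometric Aspects of Harmonic Analysis, Springer, 2021.

\bibitem[C]{C} A. Carbery, \emph{An almost-orthogonality principle with applications to maximal functions associated to convex bodies}, Bull. Amer. Math. Soc. 14 (1986).

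\bibitem[DR]{DR} J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. 84 (1986).

\bibitem[HKS]{HKS} A. W. Harrow, A. Kolla and L. J. Schulman, \emph{Dimension-free $L_2$ maximal inequality for spherical means in the hypercube}, Theory Comput. 10 (2014).

\bibitem[HNW]{HNW} M. Hormozi, J. Niksi\'nski and B. Wr\'obel, \emph{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls and spheres}, arXiv:2609.10763.

\bibitem[JS]{JS} K. Jin and Q. Su, \emph{Full-radius dimension-free maximal inequalities for discrete Euclidean balls}, arXiv:2609.08433.

\bibitem[JSW]{JSW} R. L. Jones, A. Seeger and J. Wright, \emph{Strong variational and jump inequalities in harmonic analysis}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem[{\L}]{L} R. {\L}y\.zwa, \emph{Dimension dependence and dimension-free $\ell^2$ estimates for variation seminorms of spherical means on the hypercube}, arXiv:2605.18713.

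\bibitem[MO]{MO} J. E. Mazo and A. M. Odlyzko, \emph{Lattice points in high-dimensional spheres}, Monatsh. Math. 110 (1990).

\bibitem[MSW1]{MSW1} M. Mirek, T. Z. Szarek and B. Wr\'obel, \emph{Dimension-free estimates for the discrete spherical maximal functions}, Int. Math. Res. Not. (2024).

\bibitem[MSW2]{MSW2} \bysame, \emph{Dimension-free estimates for discrete maximal functions related to normalized Gaussians}, preprint, 2025.

\bibitem[MSZ1]{MSZ1} M. Mirek, E. M. Stein and P. Zorin-Kranich, \emph{Jump inequalities via real interpolation}, Math. Ann. 376 (2020).

\bibitem[MSZ2]{MSZ2} \bysame, \emph{A bootstrapping approach to jump inequalities and their applications}, Anal. PDE 13 (2020).

\bibitem[NSW]{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. 75 (1978).

\bibitem[NW]{NW} J. Niksi\'nski and B. Wr\'obel, \emph{Dimension-free estimates for discrete maximal functions and lattice points in high-dimensional spheres and balls with small radii}, arXiv:2503.16952.

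\bibitem[STX]{STX} J. Shao, H. Tang and Z. Xu, \emph{Optimal dimension-dependent $\ell^p$ and $\ell^{1,\infty}$ estimates of the discrete Riesz transforms}, arXiv:2606.19841.

\bibitem[S1]{S1} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Ann. of Math. Stud. 63, Princeton Univ. Press, 1970.

\bibitem[S2]{S2} \bysame, \emph{The development of square functions in the work of A. Zygmund}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem[SS]{SS} E. M. Stein and J.-O. Str\"omberg, \emph{Behavior of maximal functions in $\R^n$ for large $n$}, Ark. Mat. 21 (1983).

\end{thebibliography}
\end{document}
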